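# Large derivatives, the Ruelle operator and the invariant line fields problem

Claude

*Autonomous unpublished manuscript*

## Introduction and main statements

Let $R$ be a rational map of degree $d\ge2$ with Julia set $J$. An *invariant line field* on $J$ is given by a non-zero $\mu\in L_\infty(J)$ with $\mu=\mu(R)\overline{R'}/R'$. Conjecturally, only the flexible Lattès maps have one.

Makienko [M1, Theorem A] excluded line fields for *convergent* maps. His condition couples the forward and backward Ruelle–Poincaré series. He also assumes simple critical points, no critical relations, a non-empty Fatou set and a postcritical set of zero area.

We show that it is enough for the terms of the forward series to tend to zero, with none of the other assumptions. The idea is to pull a disc back along an orbit and to cut a piece out of it whenever a critical value is in the way. The cost of a cut is a product of two factors, and each factor is square summable because it measures one of a family of disjoint sets. By a separate argument we remove the area assumption for convergent maps.

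### Main results

Let $C$ be the set of critical points in $J$. For $c\in C$ let $k(c)\ge1$ be the least integer such that the orbit of $v(c)=R^{k(c)}(c)$ contains no critical point. Thus $v(c)=R(c)$ unless $c$ lands on another critical point. Put $V=\{v(c):c\in C\}$.

We choose the coordinate so that $\infty$ is an attracting or repelling periodic point not in $V$. Distances and derivatives are Euclidean, except that $\|\cdot\|$ denotes the spherical norm of a derivative.

**Definition.** Let $U(c,\delta)$ be the component of $R^{-k(c)}(B(v(c),\delta))$ containing $c$. The *expansion at scale $\delta$* is
$$\Lambda(\delta)=\inf\left\{\frac{\delta\,|(R^n)'(v)|}{\operatorname{diam}U(c,\delta)}\ :\ v\in V,\ c\in C,\ n\ge0,\ R^n(v)\in U(c,\delta)\right\},$$
where $\inf\emptyset=\infty$.

**Theorem A.** *There is a constant $K$, depending only on $d$, with the following property. If $\limsup_{\delta\to0}\Lambda(\delta)>K$, then either $J$ carries no invariant line field or $R$ is a flexible Lattès map.*

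Multiple critical points, critical relations, indifferent cycles and $J=\overline{\mathbb C}$ are not excluded by assumption. Expansion is needed only at visits to $C$, and only along a sequence of scales.

**Corollary A.** *Suppose that for each $v\in V$ either $\|(R^n)'(v)\|\to\infty$ or the orbit of $v$ does not accumulate on $C$. Then either $J$ carries no invariant line field or $R$ is a flexible Lattès map.*

This contains the Collet–Eckmann case and the "conjectural" harmonic case of [M1, Corollary A]. The later criteria of this kind for general rational maps [M2], [L2], [As], [R], [RS] require the summability condition $\sum_n\|(R^n)'(v)\|^{-1}<\infty$. Corollary A requires no rate of growth.

The main step also gives the backward contraction property of Rivera-Letelier [R].

**Theorem B.** *Suppose that $\|(R^n)'(R(c))\|\to\infty$ for every $c\in C$. Then $R$ is backward contracting. That is, for every $M\ge2$ and all small $\delta$, each component $W$ of $R^{-n}(U(c,\delta))$, with $c\in C$, $n\ge0$ and $\operatorname{dist}(W,V)\le\delta$, has $\operatorname{diam}W<\delta/M$.*

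For interval maps this is due to Bruin, Rivera-Letelier, Shen and van Strien [BRSS]. For complex maps it was known under summability [R], and for at most finitely renormalizable polynomials without indifferent cycles [LS]. These are still the two cases listed in [Ji, Fact 1.3].

By Theorem B and [R, Corollary 8.3], the Main Theorem of [RS] applies to every map as in Theorem B that has no indifferent cycle. In particular, its Julia set is the sphere or has zero area.

We now turn to the Ruelle operator
$$R^*q(z)=\sum_{R(y)=z}\frac{q(y)}{R'(y)^2}.$$
The normalization above is not needed in the remaining statements.

**Theorem C.** *Let $q$ be locally integrable on $\mathbb C$, and let $\bar\partial q$ be a finite measure. If $q|_J$ is a non-zero fixed point of $R^*$ in $L_1(J)$, then $R$ is a flexible Lattès map.*

Cabrera and Makienko [CM] prove such a statement under restrictions on the postcritical set.

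Suppose that $\infty$ is a fixed point in the Fatou set, and put $\tau_x(z)=1/(z-x)$. Then $A_N\tau_x=\frac1N\sum_{n<N}(R^*)^n\tau_x$ is a finite linear combination of functions $\tau_a$.

**Definition.** Such a map is *convergent* if there is a forward orbit in $\mathbb C$ with at least $2d$ points such that, for each of its points $x$, the measures $\bar\partial A_N\tau_x$ have bounded total variation along a subsequence.

This bound is the form in which convergence is used in [M1] (see the proof of Theorem 29 there), and we take it as the definition.

**Corollary B.** *A convergent map has no invariant line field on $J$, whatever the area of its postcritical set.*

**Corollary C.** *If $\sum_n\|(R^n)'(v)\|^{-1}<\infty$ for one critical value $v$, then $R$ is not structurally stable.*

The earlier versions of Corollary C [M2], [L2], [As] need an additional hypothesis. In [L2] and [As] it is that every continuous function on $\omega(v)$ be a uniform limit of functions holomorphic near $\omega(v)$.

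We do not prove the full conjecture. In particular, we have not been able to replace $K$ by $0$ in Theorem A, which would cover all maps whose derivatives along the orbits of $V$ are bounded below.

## Cutting a simply connected domain

For a simply connected domain $\Omega\subsetneq\mathbb C$ let $\sigma_\Omega(z)$ be the conformal radius at $z$. The hyperbolic metric is $2|dz|/\sigma_\Omega$, and $\Omega\supset B(z,\sigma_\Omega(z)/4)$ by Koebe's theorem.

**Lemma 1.** *Let $\gamma$ be the hyperbolic geodesic joining distinct points $y,\zeta\in\Omega$, and let $\log(1/t)$ be its hyperbolic length.*

1. *If $g:\Omega\to\mathbb C$ is univalent and $D$ is the Euclidean length of $g(\gamma)$, then*
$$4t^2D^2\le|g'(y)|\,\sigma_\Omega(y)\,|g'(\zeta)|\,\sigma_\Omega(\zeta).$$
2. *There is an open set $S$, with $\zeta\in S\subset\Omega$ and area at least $\pi\sigma_\Omega(\zeta)^2/4$, that has the following property. If $t<1/2$, then $\Omega\setminus S$ contains a simply connected domain $\Omega'\ni y$ with $\sigma_{\Omega'}(y)\ge(1-8t^2)\sigma_\Omega(y)$.*

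*Proof.* Let $\phi$ map the upper half-plane $\mathbb H$ conformally onto $\Omega$, with $\phi(i)=y$ and $\phi(it)=\zeta$. Recall that $\sigma_{\mathbb H}(z)=2\operatorname{Im}z$.

(1) Put $p(s)=2s|(g\circ\phi)'(is)|$. Koebe's distortion theorem gives $|d\log p/d\log s|\le2$. Hence
$$D=\int_t^1p(s)\frac{ds}{2s}\le\int_0^\infty\min\left(\frac{p(1)}{s^2},\frac{p(t)s^2}{t^2}\right)\frac{ds}{2s}=\frac{\sqrt{p(1)p(t)}}{2t}.$$
Here $p(1)=|g'(y)|\sigma_\Omega(y)$ and $p(t)=|g'(\zeta)|\sigma_\Omega(\zeta)$.

(2) Take $S=\phi(B(it,t))$. By the mean value inequality its area is at least $\pi t^2|\phi'(it)|^2=\pi\sigma_\Omega(\zeta)^2/4$. Take $\Omega'=\phi(\mathbb H\cap\{|z|>2t\})$. The map $z+4t^2/z$ sends $\mathbb H\cap\{|z|>2t\}$ conformally onto $\mathbb H$, so
$$\frac{\sigma_{\Omega'}(y)}{\sigma_\Omega(y)}=\frac{1-4t^2}{1+4t^2}\ge1-8t^2.\qquad\square$$

## Backward contraction

A *pullback of order $n$* of a domain $Y$ is a component of $R^{-n}(Y)$. Let $\ell(c)$ be the local degree of $R^{k(c)}$ at $c$. Then $2\le\ell(c)\le L:=2^{2d-2}$. Put $U(\delta)=\bigcup_{c\in C}U(c,\delta)$.

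**Facts.** The following hold for all sufficiently small $\delta$.

- **(F1)** A branch of $(R^{k(c)}-v(c))^{1/\ell(c)}$ maps $U(c,\delta)$ conformally onto $B(0,\delta^{1/\ell(c)})$. So $U(c,\delta)$ is asymptotically a round disc centred at $c$, of radius $\mathrm{const}\cdot\delta^{1/\ell(c)}$. It contains no other critical point.
- **(F2)** $U(\delta)$ misses the orbit of $\infty$ and the orbits of the critical points in the Fatou set. Hence pullbacks of $U(c,\delta)$ lie in $\mathbb C$, and any critical point in them belongs to $C$.
- **(F3)** If $0\le i<k(c')$ and $R^i(U(c',\delta))$ meets $U(c,\delta)$, then $R^i(c')=c$. In that case $U(c',\delta)$ is a pullback of $U(c,\delta)$ of order $i$ and degree at most $L$. Moreover $U(c',\delta)\cap R^{-i}(U(c,\delta'))=U(c',\delta')$ for $\delta'\le\delta$.

For (F2), recall that an orbit in the Fatou set can accumulate on $J$ only at a parabolic cycle. For (F3), note that $R^i(c')=c$ implies $v(c')=v(c)$ and $k(c')=k(c)+i$.

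The next lemma replaces Przytycki's method of shrinking neighbourhoods [P], which uses round discs and needs a summable sequence of losses.

**Lemma 2.** *Let $H\ge100$, $N=(20H)^L$ and $\varepsilon=2^{-15}d^{-1}H^{-2}$. Let $\delta$ be sufficiently small and suppose that $\Lambda(N\delta)\ge N/\varepsilon$. Let $y_0\in U(c,\delta)$, and let $y_1,\dots,y_n\notin U(\delta)$ satisfy $R(y_j)=y_{j-1}$. Put $r=\operatorname{diam}U(c,\delta)$.*

*Then the branch $g_n$ of $R^{-n}$ with $g_n(y_0)=y_n$ extends univalently to $B(y_0,Hr)$, and*
$$\operatorname{diam}g_n(U(c,2\delta))\le\frac{64}{H}\max\big(\delta,\operatorname{dist}(y_n,V)\big).$$

*Proof.* By (F2) none of $y_1,\dots,y_n$ is critical. So the germs $g_j$ of $R^{-j}$ with $g_j(y_0)=y_j$ are defined. Put $s_j=r|g_j'(y_0)|$ and $\Omega_0=B(y_0,8Hr)$. By (F1),
$$B(c,r/3)\subset U(c,\delta),\qquad U(c,2\delta)\subset B(y_0,2r),\qquad \Omega_0\subset U(c,N\delta).$$
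Suppose $g_j$ extends to a subdomain of $\Omega_0$ and $g_j(\zeta)=v\in V$. Then $R^j(v)\in U(c,N\delta)$, so the hypothesis gives
$$|g_j'(\zeta)|\le\varepsilon\delta/r.\tag{1}$$

*First step: consequences of univalence.* Assume that $g_j$, and hence each $g_i$ with $i\le j$, extends to $B(y_0,Hr)$. By Koebe's theorem,
$$\frac{s_j}{2r}\le|g_j'|\le\frac{2s_j}{r}\ \text{ on }B(y_0,2r),\qquad g_j(B(y_0,2r))\subset B(y_j,4s_j).\tag{2}$$
We claim that
$$s_j\le\frac8H\max(\delta,|y_j-v|)\quad\text{for all }v\in V.\tag{3}$$
Indeed, suppose $|y_j-v|<Hs_j/8$. By the one-quarter theorem $v=g_j(\zeta)$ with $\zeta\in B(y_0,Hr/2)$. The distortion theorem gives $|g_j'(\zeta)|\ge\frac4{27}s_j/r$, and (1) gives $s_j\le7\varepsilon\delta\le8\delta/H$.

Let $Q=B(c,r/6)$. We also claim that
$$g_0(Q),\dots,g_j(Q)\ \text{ are pairwise disjoint.}\tag{4}$$
For $1\le i\le j$ the map $g_i$ omits the critical point $c$, so $|y_i-c|\ge Hs_i/4$. By (2), $g_i(Q)\subset B(y_i,|y_i-c|/2)$. Since $|y_i-c|\ge r/3$, this disc misses $Q$. If $g_i(Q)$ met $g_{i'}(Q)$ with $i<i'$, then applying $R^i$ would show that $Q$ meets $g_{i'-i}(Q)$. This proves (4).

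By (2) and (3), it remains only to extend $g_n$ to $B(y_0,Hr)$.

*Second step: the cuts.* Starting from $(0,\Omega_0)$, we construct pairs $(j,\Omega)$ such that $\Omega\subset\Omega_0$ is simply connected, $y_0\in\Omega$, the germ $g_j$ extends to $\Omega$, and
$$\sigma_\Omega(y_0)\ge4Hr.\tag{5}$$
By (5), $\Omega\supset B(y_0,Hr)$, so the first step applies.

Let $j<n$. Consider the germ of $R^{-1}$ sending $y_j$ to $y_{j+1}$. If it continues along every hyperbolic geodesic of $g_j(\Omega)$ issuing from $y_j$, then it extends to $g_j(\Omega)$, and we pass to $(j+1,\Omega)$.

Otherwise there is a geodesic $\gamma$ of $\Omega$, from $y_0$ to some point $\zeta$, such that the lift of $g_j(\gamma)$ starting at $y_{j+1}$ ends at a critical point $c'$. We have $R^{j+1}(c')=\zeta\in U(c,N\delta)$, so $c'\in C$.

We check that $k(c')=1$. None of $R(c'),\dots,R^j(c')$ is critical, since $R^j$ is univalent on $g_j(\Omega)$. So $k(c')>1$ would force $k(c')>j+1$. Then (F3), at scale $N\delta$, would put the lift inside $U(c',N\delta)$ and $y_{j+1}$ inside $U(c',\delta)$, contrary to assumption.

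Thus $v=g_j(\zeta)=v(c')$ belongs to $V$. Let $D$ be the length of $g_j(\gamma)$. If $D<\delta$, then $g_j(\gamma)\subset B(v,\delta)$, and again $y_{j+1}\in U(c',\delta)$. Therefore
$$D\ge\max(\delta,|y_j-v|).\tag{6}$$
Let $t$ and $S$ be given by Lemma 1. That lemma, (1) and $\sigma_\Omega(y_0)\le8Hr$ yield
$$t^2\le2H\varepsilon\cdot\frac{\delta s_j}{D^2}\cdot\frac{\sigma_\Omega(\zeta)}{r}.\tag{7}$$
We now *cut*, that is, we replace $(j,\Omega)$ by $(j,\Omega')$. The third step shows that $t<1/2$ and that (5) survives.

After the cut, $v\notin g_j(\Omega')$. So each pair $(j,v)$ causes at most one cut, and the construction reaches $j=n$ in finitely many moves.

*Third step: the total cost.* All sums below run over the cuts already made together with the proposed one.

The sets $S$ are pairwise disjoint subsets of $\Omega_0$. Hence
$$\sum\sigma_\Omega(\zeta)^2\le(16Hr)^2.\tag{8}$$

For a cut with data $(j,v,D)$, (3) and (6) give $4s_j\le D$. By (2), the set $g_j(Q)$ has area at least $\pi s_j^2/144$, and $|z-v|+\delta\le3D$ on it. Summing over the cuts with a given $v$ and using (4), we get
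$$\sum\frac{\pi s_j^2}{144\,(3D)^4}\le\iint_{\mathbb C}\frac{dA(z)}{(|z-v|+\delta)^4}=\frac{\pi}{3\delta^2}.$$
Since $144\cdot27<64^2$ and $\#V\le d^2$, the sum over all cuts satisfies
$$\sum\frac{\delta^2s_j^2}{D^4}\le(64d)^2.\tag{9}$$

By (7), (8), (9) and the Cauchy–Schwarz inequality,
$$\sum t^2\le2H\varepsilon\cdot64d\cdot16H=\frac1{16}.$$
So $t\le1/4$, and after the proposed cut the conformal radius at $y_0$ is at least
$$8Hr\prod(1-8t^2)\ge8Hr\Big(1-8\sum t^2\Big)\ge4Hr.$$
This is (5). $\square$

We pass to arbitrary pullbacks by induction on the returns, as in [R].

**Proposition 3.** *Let $M\ge2$ and $H=200M$, and let $\delta$ be as in Lemma 2. Then every pullback $W$ of $U(c,\delta)$, $c\in C$, with $\operatorname{dist}(W,V)\le\delta$ has $\operatorname{diam}W<\delta/M$.*

*Proof.* Let $W$ have order $n$, and assume the statement for smaller orders. Choose $y_n\in W$ with $\operatorname{dist}(y_n,V)<2\delta$. Put $y_j=R^{n-j}(y_n)$ and $W_j=R^{n-j}(W)$. Let $i\le n$ be the largest index with $y_i\in U(\delta)$, say $y_i\in U(c',\delta)$.

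We claim that $W_i\subset U(c',2\delta)$. If $i<k(c')$, then $W_i=U(c',\delta)$ by (F3). Otherwise $W_{i-k(c')}$ has order less than $n$ and meets $B(v(c'),\delta)$. By induction it lies in $B(v(c'),2\delta)$, which proves the claim.

Apply Lemma 2 to $y_i,\dots,y_n$. The pullback of $U(c',2\delta)$ containing $y_n$ contains $W$, so $\operatorname{diam}W\le128\delta/H<\delta/M$. $\square$

**Lemma 4.** *Under the hypothesis of Corollary A, $\Lambda(\delta)\to\infty$ as $\delta\to0$.*

*Proof.* Let $R^n(v)\in U(c,\delta)$ and $k=k(c)$. By (F1) and the chain rule,
$$|(R^{n+k})'(v)|\le\mathrm{const}\cdot\frac{\delta\,|(R^n)'(v)|}{\operatorname{diam}U(c,\delta)}.$$
The point $R^{n+k}(v)$ is close to $V\subset\mathbb C$, so the left side is comparable to $\|(R^{n+k})'(v)\|$. For small $\delta$ only those $v$ occur whose orbit accumulates on $C$. These orbits do not meet $C$, so the least possible $n$ tends to infinity as $\delta\to0$. $\square$

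*Proof of Theorem B.* By Lemma 4, Proposition 3 applies for every $M$ and all small $\delta$. $\square$

## Line fields on the Julia set

Call $\delta$ *good* if (F1)–(F3) hold and the conclusion of Proposition 3 holds with $M=16$.

Let $\delta$ be good, and let $W$ be a pullback of $U(c,\delta)$ of order $i$ that contains a critical point $c'$. There are two possibilities.

- **(a)** $i<k(c')$. Then $W=U(c',\delta)$ and $R^i|_W$ has degree at most $L$, by (F3).
- **(b)** $i\ge k(c')$. Then $R^{k(c')}(W)$ is a pullback containing $v(c')$, so it has diameter less than $\delta/16$. Hence $W\subset U(c',\delta/2)$.

In both cases $W$ contains only one critical point. By the Riemann–Hurwitz formula, *every pullback of a simply connected subdomain of $U(c,\delta)$ is simply connected.*

To treat orbits that stay away from $C$, we adapt the covering argument of Mañé [Mn2] and Shishikura–Tan [ST].

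Choose a finite set of Fatou points and repelling periodic points that comes within $\eta=10^{-6}\delta$ of every point of the $\delta$-neighbourhood $B(V,\delta)$ of $V$. Add $\infty$ and the critical points in the Fatou set. Let $Z$ be the closure of the union of the forward orbits of all these points. Then $R(Z)\subset Z$, and $Z\cap J$ consists of finitely many repelling or parabolic cycles.

Put $T=\{R^i(c):c\in C,\ 0\le i<k(c)\}$. Call a disc $\Delta=B(a,\rho)$ *admissible* if $B(a,2\rho)$ misses $Z\cup T$, and write $\Delta'=B(a,3\rho/2)$.

**Lemma 5.** *Let $\delta$ be good and $\Delta$ admissible.*

1. *Every pullback of $\Delta$ that meets $B(V,\delta)$ has diameter at most $\delta/16$.*
2. *Let $W_0=\Delta',W_1,W_2,\dots$ be successive pullbacks under $R$. If $W_j$ is the first to contain a critical point $c$, then $c\in C$ and $W_j\subset U(c,\delta/2)$.*

*Proof.* We first show that (1), for all admissible discs and order $j-1$, implies (2) for the index $j$.

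Since $\Delta'$ misses $Z\cup T$, we have $c\in C$ and $j\ge k(c)$. The point $R^{k(c)-1}(c)$ is critical, so the minimality of $j$ gives $k(c)=1$. Thus $W_{j-1}$ contains $v=v(c)$, and $R^{j-1}:W_{j-1}\to\Delta'$ is conformal. Let $g$ be its inverse.

Divide the segment from $R^{j-1}(v)$ to any point of $\Delta'$ into seven equal parts. Each part lies in an admissible disc of radius $\rho/4$. Applying (1) to these discs in turn, we see that the $g$-image of each part starts in $B(v,\delta)$ and has diameter at most $\delta/16$. Hence $W_{j-1}\subset B(v,\delta/2)$, which gives (2).

Now we prove (1) by induction on the order $n$. Let $W$ be a pullback of $\Delta$ of order $n$ that meets $B(V,\delta)$. Let $W_0,\dots,W_n$ be the successive pullbacks of $\Delta'$ with $W\subset W_n$.

If one of them contains a critical point, then (2) is available. It shows that $W$ lies in a pullback of $U(c,\delta)$, and the bound follows because $\delta$ is good.

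Otherwise $W=g(\Delta)$, where $g$ is univalent on $\Delta'$ and omits $Z$. Some $z\in\Delta$ has $\operatorname{dist}(g(z),Z)\le\eta$, so $\rho|g'(z)|\le8\eta$ by the one-quarter theorem. The distortion of $g$ on $\Delta$ is at most $5^4$. Hence $\operatorname{diam}W\le10^4\eta<\delta/16$. $\square$

The next lemma is a form of the blow-up argument of McMullen [Mc] and Shen [Sh]. If $R^n(x)\in Y$, let $X(n,Y)$ be the pullback of $Y$ of order $n$ containing $x$, and let $\deg(n,Y)$ be the degree of $R^n$ on it.

**Lemma 6.** *Let $x$ be a Lebesgue point of an invariant line field $\mu$ on $J$, with $\mu(x)\ne0$. Let $\theta<1$ and $n_m\to\infty$. Let $\chi_m:Y_m\to\mathbb D$ be conformal maps of uniformly bounded domains, with*
$$R^{n_m}(x)\in Y_m^\theta:=\{|\chi_m|<\theta\}.$$
*Assume that the domains $X_m=X(n_m,Y_m)$ are simply connected subsets of $\mathbb C$, and that $\deg(n_m,Y_m)$ is bounded. Then:*

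1. *$\deg(n_m,Y_m^\theta)\le2$ for infinitely many $m$;*
2. *if $Y_m$ and $\chi_m$ do not depend on $m$, then $R$ is a flexible Lattès map.*

*Proof.* Let $\phi_m:\mathbb D\to X_m$ be conformal, with $\phi_m(0)=x$ and $\phi_m'(0)>0$. No subsequence of the iterates is bounded near $x\in J$, so $\phi_m'(0)\to0$.

The maps $\beta_m=\chi_m\circ R^{n_m}\circ\phi_m$ are Blaschke products of bounded degree with $|\beta_m(0)|<\theta$. Along a subsequence, $\beta_m$ converges to a non-constant finite Blaschke product $\beta$, and $(\phi_m-x)/\phi_m'(0)$ converges to a univalent map $h$.

Since $x$ is a Lebesgue point, $\phi_m^*\mu\to h^*\mu_0$ locally in $L_1$, where $\mu_0$ is the constant $\mu(x)$. By invariance,
$$\phi_m^*\mu=\beta_m^*(\chi_m^{-1})^*\mu.\tag{10}$$

(1) Put $G=h(\mathbb D)$ and $F=\beta\circ h^{-1}:G\to\mathbb D$. Let $\tau$ be a local conformal map with $F\circ\tau=F$. Away from critical points, $h^{-1}\tau h$ is a limit of local maps $\tau_m$ with $\beta_m\circ\tau_m=\beta_m$. So (10) gives $\tau^*\mu_0=\mu_0$. Thus $\tau'$ is real, and hence constant.

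It follows that every critical point $z_0$ of $F$ is simple, with local involution $\tau(z)=2z_0-z$. The identity $F\circ\tau=F$ holds on the component $G_0$ of $G\cap\tau(G)$ containing $z_0$. If $z\in G\cap\partial G_0$, then $\tau(z)\in\partial G$, and properness of $F$ gives $|F(z)|=1$, which is impossible. So $G_0=G$.

Two distinct critical points would therefore make $F$ invariant under a non-trivial translation, although $F$ has finite degree. Hence $\deg\beta\le2$.

Choose $\rho<1$ with $|\beta|>\theta$ on $\rho\le|z|<1$. For large $m$, the component of $\{|\beta_m|<\theta\}$ containing $0$ lies in $B(0,\rho)$, where $\beta_m$ has at most two zeros. This proves (1).

(2) Let $m\to\infty$ in (10). On a small disc in $Y_m$, the differential $\mu$ is then the pullback of the non-zero constant $\mu_0$ by a conformal map. In particular this disc lies in $J$. By [Mc, Lemma 3.16], a rational map with an invariant line field that is holomorphic on a non-empty open subset of $J$ is a flexible Lattès map. $\square$

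*Proof of Theorem A.* Let $K=N/\varepsilon$, with $N$ and $\varepsilon$ as in Lemma 2 for $H=3200$. By Proposition 3 there are arbitrarily small good $\delta$.

Let $\mu$ be an invariant line field on $J$. Choose a Lebesgue point $x\in J\cap\mathbb C$ with $\mu(x)\neq0$ whose orbit is infinite and contains no critical point.

*Case 1: for some good $\delta$, we have $\deg(n,U(c,\delta/2))\le2$ whenever $c\in C$ and $R^n(x)\in U(c,\delta/2)$.*

Suppose $\omega(x)\subset Z\cup T$. Then $\omega(x)$ is finite, hence a cycle. Since $T$ contains no periodic point, this cycle is repelling or parabolic. But an infinite orbit in $J$ cannot converge to such a cycle.

So there is an admissible disc $\Delta$ centred at a point of $\omega(x)$. Choose $n_m\to\infty$ with $R^{n_m}(x)\in\Delta$, and pull $\Delta'$ back along the orbit of $x$. The pullbacks are conformal until one contains a critical point $c$. That one lies in $U(c,\delta/2)$ by Lemma 5.

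Hence $X(n_m,\Delta')$ is simply connected and $\deg(n_m,\Delta')\le2d$. By Lemma 6(2), $R$ is a flexible Lattès map.

*Case 2: for every good $\delta$ there are $n$ and $c$ with $\deg(n,U(c,\delta/2))\ge3$.*

Take the least such $n$. For $0\le i\le n$ let $W_i$ be the pullback of $U(c,\delta)$ of order $i$ containing $R^{n-i}(x)$. We claim that $\deg(n,U(c,\delta))\le2dL$.

If no $W_i$ is of type (b), the degree is at most $L$ by (a). Otherwise let $W_i\subset U(c',\delta/2)$ be the first of type (b). Then $W_{i-1}\to W_0$ has degree at most $L$, and $W_i\to W_{i-1}$ has degree at most $d$. By the minimality of $n$, the map $W_n\to W_i$ has degree at most $2$. This proves the claim.

Take good $\delta_m\to0$ for which $c$ is the same. The corresponding times $n_m$ tend to infinity, because the orbit of $x$ avoids $c$. Apply Lemma 6(1) with $Y_m=U(c,\delta_m)$ and $\theta=2^{-1/\ell(c)}$, taking for $\chi_m$ the rescaled map of (F1). Then $Y_m^\theta=U(c,\delta_m/2)$, and we obtain a contradiction. So Case 2 does not occur. $\square$

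*Proof of Corollary A.* Combine Lemma 4 and Theorem A. $\square$

## Fixed points of the Ruelle operator

We start with two standard properties of the Cauchy transform $\widehat\nu=\frac1{\pi z}*\nu$ of a finite measure $\nu$.

**Facts.**

1. The map $\nu\mapsto\widehat\nu$ sends sets of bounded total variation to locally precompact subsets of $L_1$. Also, $\widehat\nu$ is locally in $L_p$ for $p<2$.
2. The function $\widehat\nu$ is approximately differentiable almost everywhere (see [ABC]). Its approximate $\bar\partial$-derivative is the density of the absolutely continuous part of $\nu$. Its approximate $\partial$-derivative is the Beurling transform of $\nu$. By the Calderón–Zygmund inequality, the latter exceeds $s$ in modulus on a set of area at most $\mathrm{const}\cdot|\nu|(\mathbb C)/s$.

By Weyl's lemma, a function $f$ with $\bar\partial f=\nu$ differs from $\widehat\nu$ by a holomorphic function. The way we use these transforms below is familiar from the work of Bishop and Browder on rational approximation.

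*Proof of Theorem C.* Suppose that $R$ is not a flexible Lattès map. Put $E=\{z\in J:q(z)\ne0\}$. Sets are considered up to zero area.

*First step: the invariant measure.* The triangle inequality $|q(z)|\le\sum_{R(y)=z}|q(y)|/|R'(y)|^2$ is an equality almost everywhere on $J$, because both sides have the same integral. So $m=|q|\,dA$ is a finite invariant measure on $J$, and $R(E)\subset E$. Also $\mu=\bar q/|q|$ satisfies the invariance equation on $E$. This observation is in [CM].

Restrict $\mu$ to an $m$-invariant subset of $E$ and spread it by pulling back. This gives an invariant line field, and disjoint subsets give disjoint supports. The space of invariant Beltrami differentials on $J$ is finite dimensional [MS], so $m$ has finitely many ergodic components.

We claim that $J\setminus E$ has positive area. Otherwise $R$ is not invertible modulo $m$-null sets, so some ergodic component has positive entropy. By Ruelle's inequality its Lyapunov exponent is positive. Then almost every $x$ in this component has infinitely many iterates in a disc whose double pulls back univalently to shrinking neighbourhoods of $x$ [PU, Chapter 11]. Lemma 6(2) gives a contradiction.

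*Second step: a space of multipliers.* Let $\varpi$ be the sum of $|\bar\partial q|$ and spherical area. Put
$$\mathcal A=\{\phi\in L_\infty(\varpi):\ \bar\partial(q\phi)=\phi\,\bar\partial q\}.$$
This subspace is weak-$*$ closed. Write $\phi=(q\phi)/q$ on $E$. The Facts give three properties, in which derivatives of $\phi$ are approximate derivatives.

- **(i)** The restrictions to $E$ of a bounded subset of $\mathcal A$ are precompact in $L_2(m)$.
- **(ii)** Each $\phi\in\mathcal A$ is approximately differentiable almost everywhere on $E$, with $\bar\partial\phi=0$ there.
- **(iii)** If $\phi_k\in\mathcal A$ converge to $\phi$ boundedly and $\varpi$-almost everywhere, then $\partial\phi_k\to\partial\phi$ locally in measure on $E$.

For (i), the functions $q\phi$ are locally precompact in $L_1$. Property (ii) is the quotient rule. For (iii), $q\phi_k\to q\phi$ locally in $L_1$, and $\phi_k\bar\partial q\to\phi\,\bar\partial q$ in total variation.

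Fix an ergodic component $E_1$. Choose a compact set $P\subset J\setminus E$ of positive area, inside a disc $\Delta\subset\mathbb C$ so small that $E_1\setminus\overline\Delta$ has positive area. Let $\psi$ be the Cauchy transform of area on $P$. It is continuous on the sphere, has first derivatives locally in $L_3$, and is holomorphic and non-constant outside $\overline\Delta$.

Put $\psi_n=\psi\circ R^n$. The distributional derivative $\bar\partial\psi_n$ vanishes outside $R^{-n}(P)$, while $q$ vanishes on $R^{-n}(P)\subset J\setminus E$. Since $q$ is locally in $L_{3/2}$, the product rule applies and gives $\psi_n\in\mathcal A$.

*Third step: the contradiction.* Composition with $R$ is an isometry of $L_2(E_1,m)$, and by (i) the orbit $(\psi_n)$ is precompact. It is therefore an almost periodic sequence in this space. Its Fourier coefficients
$$\phi_\lambda=\lim_{N\to\infty}\frac1N\sum_{n<N}\lambda^{-n}\psi_n,\qquad|\lambda|=1,$$
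satisfy $\phi_\lambda\circ R=\lambda\phi_\lambda$. They are restrictions to $E_1$ of elements of $\mathcal A$, by weak-$*$ compactness.

By ergodicity $|\phi_\lambda|$ is constant on $E_1$. Differentiating $|\phi_\lambda|^2$ and using (ii), we get $\partial\phi_\lambda=0$ almost everywhere on $E_1$.

By the Bochner–Fejér theorem there are non-negative trigonometric polynomials $p_k(n)$ of mean one such that
$$f_k=\lim_{N\to\infty}\frac1N\sum_{n<N}p_k(n)\psi_n$$
tends to $\psi$ in $L_2(E_1,m)$. Each $f_k$ is a finite combination of the $\phi_\lambda$, so $\partial f_k=0$ on $E_1$. Each $f_k$ also extends to an element of $\mathcal A$ of norm at most $\sup|\psi|$.

By Mazur's lemma in $L_2(\varpi)$, suitable convex combinations of these extensions converge boundedly and $\varpi$-almost everywhere to an element of $\mathcal A$ that equals $\psi$ on $E_1$. By (iii), $\psi'=0$ almost everywhere on $E_1\setminus\overline\Delta$. This is impossible, since $\psi$ is holomorphic and non-constant outside $\overline\Delta$. $\square$

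*Proof of Corollary B.* Let $\mu\in L_\infty(J)$ be invariant, and let $\xi(a)=\iint\mu\tau_a\,dA$ be its potential. Let $x$ be a point of the orbit in the definition.

By the Facts, a subsequence of $A_N\tau_x$ converges locally in $L_1$ to the Cauchy transform $q$ of a finite measure. Since $J$ is compact in $\mathbb C$, the restriction $q|_J$ is fixed by $R^*$. The Fatou set is non-empty, so $R$ is not a Lattès map, and $q|_J=0$ by Theorem C. Invariance gives $\xi(x)=\iint\mu\,A_N\tau_x\,dA$ for all $N$, so $\xi(x)=0$.

We finish as in [M1]. Regard $\xi$ as a continuous vector field vanishing at $\infty$. By invariance of $\mu$, the expression $\xi\circ R-R'\xi$ is a holomorphic section of the pullback of the tangent bundle, which has degree $2d$. It vanishes on the orbit and at $\infty$, so it vanishes identically.

Thus $\xi=0$ at all repelling periodic points, and hence on $J$. Off $J$ the function $\xi$ is holomorphic, so $\xi\equiv0$ by the maximum principle. Therefore $\mu=0$. $\square$

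*Proof of Corollary C.* We use the fixed point constructed by Levin [L1] and Makienko [M2].

Suppose $R$ is structurally stable. Then its critical points are simple, with infinite and disjoint orbits. It has no indifferent cycles and, by [Mn1], no Herman rings. Normalize $R$ to fix $0,1,\infty$, and put
$$\gamma_a(z)=\frac{a(a-1)}{z(z-1)(z-a)},\qquad q=\sum_{n\ge0}\frac{\gamma_{R^n(v)}}{(R^n)'(v)}.$$
The $L_1$-norm of $\gamma_a$ and the total variation of $\bar\partial\gamma_a$ are $O(1+|a|^2)$. So the hypothesis implies that $q\in L_1(\mathbb C)$ and that $\bar\partial q$ is a finite measure. This measure has an atom at $v$, so $q\ne0$.

Let $\Gamma$ be the span of the $\gamma_w$, where $w$ runs over the critical values. Comparing poles shows that $R^*\gamma_a-\gamma_{R(a)}/R'(a)\in\Gamma$ for each $a=R^n(v)$. Hence $q-R^*q\in\Gamma$.

Every invariant Beltrami differential on the sphere annihilates $q-R^*q$. For a structurally stable map these differentials separate the points of $\Gamma$ [CMP, Lemma 2.1]. So $R^*q=q$.

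Lattès maps have finite critical orbits, so Theorem C gives $q=0$ on $J$. The Fatou set consists of attracting basins, and $|q|\,dA$ is a finite invariant measure. By Poincaré recurrence, $q=0$ on the Fatou set as well. This contradicts $q\ne0$. $\square$

## References

[ABC] G. Alberti, S. Bianchini, G. Crippa, *On the $L^p$-differentiability of certain classes of functions*, Rev. Mat. Iberoam. 30 (2014).

[As] M. Astorg, *Summability condition and rigidity for finite type maps*, arXiv:1602.05172.

[BRSS] H. Bruin, J. Rivera-Letelier, W. Shen, S. van Strien, *Large derivatives, backward contraction and invariant densities for interval maps*, Invent. Math. 172 (2008).

[CM] C. Cabrera, P. Makienko, *On the fixed points of the Ruelle operator*, arXiv:1503.01430.

[CMP] C. Cabrera, P. Makienko, A. Poirier, *On the Abel–Nörlund–Voronoi summability and instability of rational maps*, arXiv:1702.03972.

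[Ji] H. Ji, *Absolute winning properties of exceptional sets for rational maps*, arXiv:2610.27796.

[L1] G. Levin, *On an analytic approach to the Fatou conjecture*, Fund. Math. 171 (2002).

[L2] G. Levin, *Perturbations of weakly expanding critical orbits*, arXiv:1111.6270.

[LS] H. Li, W. Shen, *On non-uniform hyperbolicity assumptions in one-dimensional dynamics*, arXiv:0911.0464.

[M1] P. Makienko, *Remarks on Ruelle operator and invariant line fields problem*, arXiv:math/0110093.

[M2] P. Makienko, *Remarks on Ruelle operator and invariant line fields problem II*, arXiv:math/0110272.

[Mc] C. McMullen, *Complex Dynamics and Renormalization*, Ann. of Math. Studies 135, 1994.

[Mn1] R. Mañé, *On the instability of Herman rings*, Invent. Math. 81 (1985).

[Mn2] R. Mañé, *On a theorem of Fatou*, Bol. Soc. Brasil. Mat. 24 (1993).

[MS] C. McMullen, D. Sullivan, *Quasiconformal homeomorphisms and dynamics III*, Adv. Math. 135 (1998).

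[P] F. Przytycki, *Iterations of holomorphic Collet–Eckmann maps: conformal and invariant measures*, Trans. Amer. Math. Soc. 350 (1998).

[PU] F. Przytycki, M. Urbański, *Conformal Fractals: Ergodic Theory Methods*, Cambridge Univ. Press, 2010.

[R] J. Rivera-Letelier, *A connecting lemma for rational maps satisfying a no-growth condition*, Ergodic Theory Dynam. Systems 27 (2007).

[RS] J. Rivera-Letelier, W. Shen, *Statistical properties of one-dimensional maps under weak hyperbolicity assumptions*, arXiv:1004.0230.

[Sh] W. Shen, *On the measurable dynamics of real rational functions*, Ergodic Theory Dynam. Systems 23 (2003).

[ST] M. Shishikura, Tan Lei, *An alternative proof of Mañé's theorem on non-expanding Julia sets*, in: The Mandelbrot Set, Theme and Variations, Cambridge Univ. Press, 2000.
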